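\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\z{\zeta}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}

\begin{document}

\title[Blow-up for the sine-Gordon equation]{Finite time blow-up for the sine-Gordon equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the sine-Gordon equation
\[
u_{tt}-\Delta u+\sin u=0\quad\text{in }(0,+\infty)\times\R^d
\]
and prove that, in every sufficiently large dimension, there are smooth compactly supported initial data whose solution becomes unbounded in finite time.
\end{abstract}

\maketitle

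\section{Introduction}
\subsection{Motivations and main results}
The subject of this paper is the regularity of the solutions of
\begin{equation}\label{main}
\begin{cases}
u_{tt}-\Delta u+\sin u=0 & \text{in }(0,+\infty)\times\R^d,\\
(u,u_t)(0)=(u_0,u_1),
\end{cases}
\end{equation}
where $u_0,u_1\in C_c^\infty(\R^d)$ are real valued. The problem has a unique smooth solution on a maximal interval $[0,T_*)$, and if $T_*<+\infty$ this solution is unbounded as $t\to T_*$ (see \cite{So} and \cite[Section 1]{T}). We ask whether $T_*$ can be finite.

At first sight a singularity seems unlikely. The energy is conserved and nonnegative, the nonlinearity is bounded with all its derivatives, and the $H^2$ norm of $u$ stays finite for all times. For $d\le9$ it does follow from the work of Heinz, Pecher, Brenner and von Wahl that $T_*=+\infty$ for all data; see \cite{BW} and \cite[Appendix A]{T}. The obstacle to higher regularity is that $\sin u$ oscillates much faster than $u$ where $u$ is large.

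Tao \cite{T} showed that this obstacle is a real one for systems. For $d\ge11$ he built a map $f:\R^2\to\R^2$, with all derivatives bounded, such that $\Box u=f(u)$ has a solution which blows up. In that construction the solution is written down first, and the non-Hamiltonian nonlinearity is then read off from it. As he points out, the method does not reach scalar equations, and it leaves open the case of \eqref{main}, which is the model problem of \cite{T}.

More recently, blow-up has been proved for the defocusing equation with an energy-supercritical power: in \cite{SWZ1} for complex solutions, and in \cite{CIP,SWZ2} for real ones. Those results concern nonlinearities which grow at infinity. To our knowledge, no blow-up result is available for a scalar equation whose nonlinearity is bounded with all its derivatives.

We show that global regularity fails for the sine-Gordon equation itself.

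\begin{theorem}\label{T1}
There exists $d_0$ such that, for every $d\ge d_0$, there are $u_0,u_1\in C_c^\infty(\R^d)$ for which the solution of \eqref{main} blows up at a time $T_*\le2$.
\end{theorem}

In odd dimensions the data are explicit and no fine tuning is required. Let $d=2k+1$, and let $V\not\equiv0$ be any radial solution of the free wave equation whose Cauchy data at $t=0$ are smooth and supported in the unit ball. We set
\begin{equation}\label{Veps}
V_\e(t,x)=\frac1\e V\Big(\frac{t-1}\e,\frac x\e\Big).
\end{equation}
By the Huygens principle, the Cauchy data of $V_\e$ at $t=0$ are supported in the shell $\{||x|-1|\le\e\}$.

\begin{theorem}\label{T2}
There exists $k_0$ with the following property. Let $k\ge k_0$, $d=2k+1$, and let $V$ be as above. Then there are $\e_0>0$ and an integer $J$ such that $T_*\le2$ whenever $0<\e<\e_0$ and
\[
(u_0,u_1)=(V_\e(0),\partial_tV_\e(0))+(h_0,h_1),
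\]
where
\begin{itemize}
\item[(i)] $h_0,h_1$ are smooth, radial and supported in $\{1/2\le|x|\le3/2\}$;
\item[(ii)] $\|h_0\|_{H^J}+\|h_1\|_{H^{J-1}}\le\e^k$.
\end{itemize}
\end{theorem}

Blow-up thus occurs for an open set of radial data supported in an annulus. These data can be taken arbitrarily small in $H^s\times H^{s-1}$, for any $s<d/2-1$. We stress that $d_0$ is not computed, so that the dimensions $10\le d<d_0$ remain open, and that the proof does not describe the singularity.

\subsection{Organization of the paper and main ideas}
Our starting point is an idea used by Bonheure, Grossi, Noris and Terracini \cite{BGNT} for the Neumann problem $-\Delta u+u=u^p$ in a ball. As $p\to+\infty$, the nonlinear term acts only on finitely many spheres, whose radii are fixed by a condition on first derivatives. The limit problem is linear, and the solution is recovered as a sum of Green functions with poles on those spheres. We carry this picture over to \eqref{main}, with the amplitude $A$ of a focusing wave in the role of $p$. If $u$ is close to $AW$, with $W$ a radial free wave, then along an incoming light cone $\sin u$ averages out, except on the spheres where $W_t=W_r$. The Green function carries the contribution of each such sphere to the origin. None of the lemmas of \cite{BGNT} is needed.

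These contributions oscillate $A$ times faster than $W$, and in high dimension they focus to an amplitude much larger than $A$. This gain is the mechanism of \cite{T}. Since our nonlinearity is prescribed, we meet two further difficulties: the shape of the new wave is not under our control, and different spheres may cancel each other.

In Section \ref{S2} we study the limit problem, for a compact class of free waves with otherwise arbitrary shape. We find a sphere which is the outermost one among those emitting a given frequency, and which is well separated from them.

In Section \ref{S3} we rule out cancellations, by a blow-up analysis at this sphere. The test functions are Gaussian wave packets, as in \cite{CF}. A sphere of radius $r$ has weight $r^k$, and for large $k$ the outermost one dominates.

In Section \ref{S4} we suppose that the solution stays smooth, and we select the place and the scale at which it is most concentrated on the axis $x=0$. The selection is a doubling argument in the spirit of \cite{PQS}. It spares us from following an infinite cascade of waves.

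In Section \ref{S5} we show that the solution must then be even more concentrated at a smaller scale. This contradiction proves the theorems.

\subsection{Notation}
\begin{itemize}
\item[-] Except in the proof of Theorem \ref{T1}, $d=2k+1$ and $k\ge20$. Radial functions are written as functions of $(t,r)$, with $r=|x|$.
\item[-] The letters $c,C,c_0,c_1$ denote positive \emph{absolute} constants; in particular they do not depend on $k$. The constants implied by $\lesssim$, $\gtrsim$ and $O(\cdot)$ may depend on $k$, on $V$, on the order of differentiation and on the limit of the sequence under consideration, but not on the index of the sequence. We write $O(\la^\infty)$ for a quantity which is $O(\la^m)$ for every $m$.
\item[-] $\langle s\rangle=(1+s^2)^{1/2}$, and $\chi:\R\to[0,1]$ is a fixed smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.
\item[-] $[G]_I=\sup\{|G(t)-G(t')|\,|t-t'|^{-1/2}:\ t\ne t'\in I\}$.
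\end{itemize}

\tableofcontents

\section{The limit problem}\label{S2}

\subsection{Free waves with a given trace on the axis}
For a continuous function $G$, let $\cP G(t,|x|)$ be the mean of $G(t+x\cdot\theta)$ over $\theta\in S^{d-1}$. This is a radial solution of the free wave equation, and $\cP G(t,0)=G(t)$. Explicitly,
\[
\cP G(t,r)=\int_\R G(t+\ell\sigma)p_k(\sigma)\,d\sigma,\qquad \ell=\frac r{\sqrt{2k}},
\]
where $p_k$ is the probability density proportional to $(1-\sigma^2/2k)_+^{k-1}$. Only the values of $G$ in $[t-r,t+r]$ enter this formula. We associate to $G$ the functions
\[
W=\partial_t\cP G,\qquad H(t,\ell)=W(t,\sqrt{2k}\,\ell).
\]
For $r>0$ they satisfy
\begin{equation}\label{free}
W_{tt}=W_{rr}+\frac{2k}rW_r,\qquad H_{tt}=\frac{H_\ell}\ell+\frac{H_{\ell\ell}}{2k}.
\end{equation}
We denote by $H_\infty$ the function obtained in place of $H$ when $p_k$ is replaced by the standard Gaussian density. We shall work in the class
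\[
\cG=\{G:\R\to\R:\ [G]_\R\le2,\ G(0)=0,\ |G(1)|=1\},
\]
which is compact for the locally uniform convergence.

\begin{lemma}\label{L:kernel}
If $[G]_{[t-r,t+r]}\le B$, then
\begin{equation}\label{bounds}
|\partial_{t,\ell}^\beta H(t,\ell)|+|\partial_{t,r}^\beta W(t,r)|\le CB\,\ell^{-1/2-|\beta|}\qquad\text{for }|\beta|\le3.
\end{equation}
Moreover, let $G_n\to G$ in $\cG$, and let $H_n$ be associated to $G_n$ and $k_n$. If $k_n=k$ for all $n$, then $H_n\to H$ in $C^3_{loc}(\R\times(0,+\infty))$. If $k_n\to\infty$, then $H_n\to H_\infty$ in the same sense.
\end{lemma}
\begin{proof}
For $j\le4$, the derivative $p_k^{(j)}$ is a sum of polynomials, with coefficients bounded uniformly in $k$, multiplied by $(1-\sigma^2/2k)_+^{k-1-m}$, $m\le4$. Hence $|p_k^{(j)}(\sigma)|\le Ce^{-\sigma^2/8}$, and $p_k^{(j)}$ converges pointwise to the corresponding derivative of the Gaussian. Differentiating the kernel we get
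\[
\partial^\beta H(t,\ell)=\ell^{-1-|\beta|}\int\big(G(t+\ell\sigma)-G(t)\big)q_\beta(\sigma)\,d\sigma,
\]
where $q_\beta$ has zero mean and is a fixed linear combination of the functions $\sigma^mp_k^{(j)}$, $m,j\le4$. This gives \eqref{bounds}, since $\partial_r=(2k)^{-1/2}\partial_\ell$. The last statements follow by dominated convergence.
\end{proof}

\subsection{The resonant spheres}
We introduce the null derivatives
\[
P=W_t+W_r,\qquad Q=W_t-W_r .
\]
When an incoming ray $t+r=y$ is fixed, we write $P(r)=P(y-r,r)$ and $Q(r)=Q(y-r,r)$, and a prime denotes the derivative along the ray. Equation \eqref{free} gives
\begin{equation}\label{transport}
P'=\frac kr(Q-P).
\end{equation}

\begin{definition}
A point $(t,r)$, with $r>0$, is a \emph{resonant sphere} of $W$ if $Q(t,r)=0$. Its \emph{frequency} is $|P(t,r)|$.
\end{definition}

As $k\to\infty$, the resonant spheres become critical points of a solution of the heat equation. We begin with this case.

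\begin{lemma}\label{L:heat}
For every $G\in\cG$ there is a point at which $\partial_tH_\infty=0$, $\partial_\ell H_\infty\neq0$ and $\partial_t^2H_\infty\ne0$.
\end{lemma}
\begin{proof}
Write $H$ for $H_\infty$, so that $H_\ell=\ell H_{tt}$. For fixed $\ell$, the primitive of $H(\cdot,\ell)$ is $O(|t|^{1/2})$ at infinity. Thus $H(\cdot,\ell)$ vanishes identically if it is monotone. This cannot happen for all $\ell$, because $G$ is not constant.

Up to a change of sign, we can therefore find $a<b$ and $\ell_0<\ell_1$ such that the minimum over $[\ell_0,\ell_1]$ of
\[
\mu(\ell)=\max_{[a,b]}H(\cdot,\ell)
\]
is larger than the maximum of $H$ on $\{a,b\}\times[\ell_0,\ell_1]$. The strong maximum principle gives $\mu(\ell_1)<\mu(\ell_0)$. Since $\mu$ is Lipschitz, $\mu'(\ell)<0$ at some $\ell\in(\ell_0,\ell_1)$. If $t\in(a,b)$ realizes $\mu(\ell)$, then $H_t(t,\ell)=0$ and $\ell H_{tt}(t,\ell)=H_\ell(t,\ell)=\mu'(\ell)<0$.
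\end{proof}

\begin{proposition}\label{P:sphere}
There are absolute constants $c_1,C$ such that the following holds for all sufficiently large $k$ and all $G\in\cG$. Up to replacing $G$ by $-G$, there exist a ray $t+r=y_*$ and numbers $r_*\ge1+2c_1$, $\eta_*>0$, such that
\begin{itemize}
\item[(i)] $Q(r_*)=0$, $P(r_*)=\eta_*$ and $\partial_tQ(y_*-r_*,r_*)\ne0$;
\item[(ii)] $C^{-1}\sqrt k\le r_*\le C\sqrt k$ and $\eta_*\ge C^{-1}k^{-1/2}$;
\item[(iii)] $r_*$ is the only $r\ge r_*-2c_1$ for which $Q(r)=0$ and $|P(r)|=\eta_*$.
\end{itemize}
\end{proposition}
\begin{proof}
\underline{Step 1}. We claim that, for some $c_0>0$ and all large $k$, every $G\in\cG$ has a resonant sphere with $\ell\ge c_0$ and $|H_\ell|\ge c_0$.

Otherwise there are $k_n\to\infty$ and $G_n\to G$ in $\cG$ such that no resonant sphere of $G_n$ has $\ell\ge1/n$ and $|\partial_\ell H_n|\ge1/n$. By Lemma \ref{L:kernel}, the functions $Q_n=\partial_tH_n-(2k_n)^{-1/2}\partial_\ell H_n$ converge locally uniformly to $\partial_tH_\infty$. This limit changes sign at the point given by Lemma \ref{L:heat}. Hence $Q_n$ has zeros converging to that point, where $\partial_\ell H_\infty\neq0$. This is a contradiction.

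\underline{Step 2}. Let $t+r=y_*$ be the ray through the sphere of Step 1, and let $\eta_*$ be the frequency of this sphere. At any resonant sphere $P=2(2k)^{-1/2}H_\ell$. So $\eta_*\ge c_0k^{-1/2}$, and every resonant sphere with frequency $\eta_*$ has $|H_\ell|\ge c_0$. By \eqref{bounds} this forces $\ell\le C$.

We define $r_*$ as the \emph{largest} radius of a resonant sphere with frequency $\eta_*$ on the ray, and we choose the sign of $G$ so that $P(r_*)=\eta_*$. Then (ii) holds, and so does (iii) for $r\ge r_*$.

At $(y_*-r_*,r_*)$ we have $c_0\le\ell\le C$ and $|H_\ell|\ge c_0$. From \eqref{free} and \eqref{bounds} we deduce that $|H_{tt}|\ge c$ there, if $k$ is large. At the same point
\[
|\partial_tQ-H_{tt}|+|Q'+H_{tt}|\le Ck^{-1/2}.
\]
This proves (i), and also that $|Q'(r_*)|\ge c$. Finally, $|Q''|\le C$ on $[r_*-1,r_*]$ by \eqref{bounds}. Therefore $Q\ne0$ on $[r_*-2c_1,r_*)$ for a small absolute $c_1$, which completes (iii).
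\end{proof}

\section{The contribution of the resonant spheres}\label{S3}

In this section $k$ is fixed and large, and $G_n\to G$ in $\cG$. We let $y_*,r_*,\eta_*$ be given by Proposition \ref{P:sphere} for $G$, assuming that its sign is the right one. By Lemma \ref{L:kernel} and property (i), there are $y_n\to y_*$ such that
\[
Q_n(y_n-r_*,r_*)=0,\qquad \eta_n:=P_n(y_n-r_*,r_*)\to\eta_* .
\]
Around the ray $t+r=y_n$ we use the null coordinates $(z,s)$, and we set
\begin{equation}\label{phi}
\phi_n(z,s)=W_n(y_n-s+z,\,s+z).
\end{equation}
Thus $\partial_z\phi_n(0,s)=P_n(s)$ and $\partial_s\phi_n(0,s)=-Q_n(s)$, where $P_n(s)$ and $Q_n(s)$ are taken along this ray. Suppose that we are given
\begin{itemize}
\item[(a)] numbers $A_n,L_n\to+\infty$ with $L_n^{k+2}\le A_n^{1/8}$;
\item[(b)] functions $b_n(\z)$, supported in $|\z|\le A_n^{1/4}$ and converging to $e^{-\z^2/2}$ in the Schwartz space;
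\item[(c)] real $C^1$ functions $E_n$ on
\[
D_n=\{|z|\le A_n^{-1/4},\ -z<s\le2L_n\},
\]
with $\sup(|E_n|+|\nabla E_n|)=o(L_n^{-k-1})$.
\end{itemize}
Dropping the index $n$, we consider
\begin{equation}\label{I}
I=\iint_{D}(s+z)^k\chi(s/L)\,e^{-iA\eta z}\,b(\sqrt Az)\,\sin(A\phi+E)\,dz\,ds .
\end{equation}

\begin{proposition}\label{P:osc}
There is an absolute constant $k_0$ such that, if $k\ge k_0$, then $\liminf_{n\to\infty}A_n|I_n|>0$.
\end{proposition}
\begin{proof}
\underline{Step 1}. We first simplify $I$. The region $s\le2A^{-1/k}$ contributes $O(A^{-3/2})$. So we may replace $\chi(s/L)$ by a cutoff $m(s)$ which is supported in $[A^{-1/k},2L]$, equals $1$ on $[2A^{-1/k},L]$, and satisfies $|m'|\lesssim1/s$. Replacing $E(z,s)$ by $E(0,s)$ changes $I$ by $O(L^{k+1}A^{-1}\sup|\nabla E|)=o(A^{-1})$. With $\z=\sqrt Az$, we obtain
\[
2iA\,I=J_+[1]-J_-[1]+o(1),
\]
where
\begin{align*}
J_\pm[\vartheta]&=\sqrt A\int s^km(s)\vartheta(s)e^{\pm iE(0,s)}B_\pm(s)\,ds,\\
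B_\pm(s)&=\int\beta(\z,s)\exp i\big(\pm A\phi(\z/\sqrt A,s)-\sqrt A\eta\z\big)\,d\z,
\end{align*}
and $\beta(\z,s)=b(\z)\big(1+\z/(\sqrt As)\big)^k$. On the domain of integration $|z|\le A^{-1/4}$ and $s\ge A^{-1/k}$. Hence $\beta\to e^{-\z^2/2}$ uniformly and, for large $n$,
\[
|\beta|+|\partial_\z\beta|+|\partial_\z^2\beta|+|\partial_s\beta|\le C\langle\z\rangle^{-5}.
\]

We shall use two estimates. For the first, we write the phase in $B_\pm$ as
\[
\pm A\phi(0,s)+\sqrt A\big(\pm P(s)-\eta\big)\z+R(\z,s).
\]
Here $R=\partial_\z R=0$ at $\z=0$, and $|\partial_\z^2R|\le C\ell^{-5/2}$ by \eqref{bounds}, with $\ell=s/\sqrt{2k}$. Two integrations by parts in $\z$ give
\begin{equation}\label{E1}
|B_\pm(s)|\le C(1+\ell^{-5})\big\langle\sqrt A\,(P(s)\mp\eta)\big\rangle^{-2}.
\end{equation}

For the second, let $\gamma>0$ be fixed, and let $\vartheta$ satisfy $|\vartheta|\le1$ and $|\vartheta'|\lesssim1+s^{-5/2}$. We claim that
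\begin{equation}\label{E2}
|Q|\ge\gamma\ \text{ on the support of }\vartheta\quad\Longrightarrow\quad J_\pm[\vartheta]\to0.
\end{equation}
Indeed $|\partial_s\phi(z,s)+Q(s)|\lesssim A^{-1/4}A^{5/(2k)}\to0$, so that $|\partial_s\phi|\ge\gamma/2$ on the domain of integration. Since $|\partial_s^2\phi|\lesssim s^{-5/2}$, one integration by parts in $s$, for fixed $\z$, gives $|J_\pm[\vartheta]|\lesssim A^{-1/2}L^{k+1}\to0$.

\underline{Step 2}. We compute the contribution of the sphere $s=r_*$. By \eqref{transport}, $P'(r_*)=-k\eta/r_*$ stays away from zero. Hence there is $a\in(0,c_1)$ such that, for large $n$,
\[
P(s)>0\quad\text{and}\quad|P(s)-\eta|\gtrsim|s-r_*|\qquad\text{for }|s-r_*|\le a.
\]
Let $\vartheta_0(s)=\chi(2(s-r_*)/a)$. Then $J_-[\vartheta_0]\to0$ by \eqref{E1}.

In $J_+[\vartheta_0]$ we set $s=r_*+\xi/\sqrt A$. By \eqref{E1} the integrand is $O(\langle\xi\rangle^{-2})$. Moreover $\nabla\phi(0,r_*)=(\eta,0)$, and $\phi$ converges in $C^2$ near $(0,r_*)$. Let $(h_{jl})$ be the limit of its Hessian matrix at this point; note that $h_{12}=-k\eta_*/r_*\ne0$. By dominated convergence,
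\[
e^{-iA\phi(0,r_*)}J_+[\vartheta_0]\to r_*^k\int\Big(\int e^{-\z^2/2}\,e^{\frac i2(h_{11}\z^2+2h_{12}\z\xi+h_{22}\xi^2)}\,d\z\Big)d\xi .
\]
The last integral has modulus $2\pi|h_{12}^2-ih_{22}(1-ih_{11})|^{-1/2}$. Now $|h_{jl}|\le C$, by \eqref{bounds} and Proposition \ref{P:sphere} (ii). Therefore
\begin{equation}\label{mainterm}
\lim_{n\to\infty}|J_+[\vartheta_0]|\ge c\,r_*^k .
\end{equation}

\underline{Step 3}. Let $\vartheta_1$ be a smooth cutoff, equal to $1$ for $s\le r_*-2c_1$ and to $0$ for $s\ge r_*-c_1$, with $|\vartheta_1'|\le C$. We show that $J_\pm[\vartheta_2]\to0$, where $\vartheta_2=1-\vartheta_0-\vartheta_1$.

By \eqref{bounds}, $P$ and $Q$ tend to zero as $s\to+\infty$, uniformly in $n$. Together with Proposition \ref{P:sphere} (iii), this provides $\gamma>0$ such that, for large $n$,
\[
|Q|+\big||P|-\eta\big|\ge3\gamma\quad\text{on the support of }\vartheta_2 .
\]
We have $J_\pm[\vartheta_2(1-\chi(Q/\gamma))]\to0$ by \eqref{E2}. On the support of $\vartheta_2\chi(Q/\gamma)$ we have $|P\mp\eta|\ge\gamma$, and \eqref{E1} bounds the remaining part by $O(A^{-1/2}L^{k+1})$.

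\underline{Step 4}. It remains to estimate $J_\pm[\vartheta_1]$, and here the dependence on $k$ matters. Let
\[
\Theta_\pm=\chi(8Q/\eta)\,\chi\big(8(P\mp\eta)/\eta\big).
\]
As in Step 3, \eqref{E2} and \eqref{E1} show that $J_\pm[\vartheta_1(1-\Theta_\pm)]\to0$. On the support of $\Theta_\pm$ we have $\pm(P-Q)\ge\eta/2$. So \eqref{transport} gives
\[
\mp P'(s)\ge\frac{k\eta}{2s}.
\]
Set $f=s^{k+1}(1+\ell^{-5})\vartheta_1\Theta_\pm$, which vanishes at $s=0$ and for $s\ge r_*-c_1$. Using \eqref{E1} and integrating by parts, we find
\begin{align*}
|J_\pm[\vartheta_1\Theta_\pm]|&\le\frac C{k\eta}\Big|\int f\,\frac{\sqrt A\,P'}{1+A(P\mp\eta)^2}\,ds\Big|\\
&=\frac C{k\eta}\Big|\int f'\arctan\big(\sqrt A(P\mp\eta)\big)\,ds\Big|\le\frac C{k\eta}\int|f'|\,ds.
\end{align*}
Since $|P'|+|Q'|\le C\ell^{-5/2}$ and $\eta\ge ck^{-1/2}$, we have $|f'|\le Ck^5s^{k+1}(1+s^{-8})$. Recalling that $1\le r_*-c_1$ and $r_*\le C\sqrt k$, we deduce that
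\[
\limsup_{n\to\infty}|J_\pm[\vartheta_1]|\le Ck^6(r_*-c_1)^k\le Ck^6e^{-c\sqrt k}\,r_*^k .
\]
Together with \eqref{mainterm} and Step 3, this yields
\[
\liminf_{n\to\infty}2A|I|\ge\big(c-Ck^6e^{-c\sqrt k}\big)r_*^k,
\]
which is positive for large $k$.
\end{proof}

\section{Behaviour of the smooth solutions as $\e\to0$}\label{S4}

From now on we fix $k\ge k_0$ and $V$, and we assume that the conclusion of Theorem \ref{T2} is false. Then there are $\e_n\to0$ and perturbations satisfying (i) and (ii), with $J=n$, whose solutions $u_n$ are smooth on $[0,2]\times\R^d$. We drop the index $n$, which is always assumed to be large.

The solution $u$ is radial. By the finite speed of propagation, it vanishes for $r\ge4$ and for $t+r\le1/2$. We denote by $v$ the free wave with the same Cauchy data as $u$.

\subsection{A priori estimates}

\begin{lemma}\label{L:energy}
For $0\le t\le2$ and every fixed $j\ge1$ we have
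\begin{gather}
\|v(t)\|_{H^j}+\|v_t(t)\|_{H^{j-1}}\lesssim\e^{k-1/2-j},\label{vj}\\
\|u(t)\|_{L^2}+\|\nabla_{t,x}(u-V_\e)(t)\|_{L^2}\lesssim\e^{k-1/2},\label{en}\\
|u(t,r)|\lesssim\e^{k-1}r^{-k},\qquad|\nabla_{t,x}u(t,r)|\lesssim\e^{k-2}r^{-k}.\label{rad}
\end{gather}
\end{lemma}
\begin{proof}
The Sobolev norms of $V(t)$ and $V_t(t)$ are bounded uniformly in $t\in\R$, as $d\ge3$. Scaling and (ii) then give \eqref{vj}, and also
\[
\|v\|_{L^2}\lesssim\e^{k-1/2},\qquad\|\nabla_{t,x}(v-V_\e)\|_{L^2}\lesssim\e^k.
\]
Since $|\sin u|\le|u|$, Duhamel's formula and Gronwall's lemma give \eqref{en}. In particular $\|\nabla_{t,x}u\|_{L^2}\lesssim\e^{k-3/2}$. As $|\nabla\sin u|\le|\nabla u|$, the energy inequality for $\nabla u$ gives $\|\nabla\nabla_{t,x}u\|_{L^2}\lesssim\e^{k-5/2}$. We obtain \eqref{rad} by applying to $u$, $u_t$ and $u_r$ the radial inequality $r^{2k}|f(r)|^2\lesssim\|f\|_{L^2}\|f_r\|_{L^2}$ of Strauss \cite{St}.
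\end{proof}

We set
\[
G(t)=\int_0^tu(t',0)\,dt'\quad\text{for }0\le t\le2,\qquad G(t)=0\quad\text{for }t<0.
\]
This is a smooth function, which vanishes for $t\le1/2$. The next lemma says that, near the axis, $u$ is close to the free wave with the same trace, however large this trace may be.

\begin{lemma}\label{L:side}
Let $e=u-\partial_t\cP G$. For $t\ge0$, $r\le1/8$ and $t+r\le2$ we have
\[
|e_t|+|e_r|\le r,\qquad|e|\le r^2 .
\]
\end{lemma}
\begin{proof}
If $t\le1/8$, then $e=0$. Otherwise we work in the triangle $\{(t',r'):\ |t'-t|\le r-r',\ r'\ge0\}$. There $e$ is a smooth radial solution of $e_{tt}-\Delta e=-\sin u$ which vanishes on the axis. Hence $e_\pm=e_t\pm e_r$ vanish on the axis, and the supremum $\kappa$ of $\max|e_\pm|/r'$ over the triangle is finite. The equation reads
\[
(\partial_r\mp\partial_t)(r^ke_\pm)=kr^{k-1}e_\mp\pm r^k\sin u .
\]
Integrating along the characteristics from the axis, we get $\kappa\le(k\kappa+1)/(k+1)$, that is $\kappa\le1$. The bound on $e$ follows by integration in $r$.
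\end{proof}

\subsection{Choice of the scale}
For $T\le2$ we set $X(T)=[G]_{(-\infty,T]}$. This number is finite, because $u$ is smooth.

\begin{proposition}\label{P:scale}
There exist $X\ge1$, $\delta\in(0,1/16]$ and $1/2\le t_0<t_0+\la\le T<2-4\delta$ such that
\begin{equation}\label{max}
|G(t_0+\la)-G(t_0)|=X\la^{1/2},\qquad X(T+4\delta)\le2X .
\end{equation}
Moreover, setting $A=X\la^{-1/2}$, we have
\begin{equation}\label{sizes}
\la\lesssim\e,\qquad\la^{-1/2}\le A\lesssim\la^{-k},\qquad\delta\gtrsim|\log\la|^{-2}.
\end{equation}
\end{proposition}
\begin{proof}
\underline{Step 1}. We show that $X(3/2)\gtrsim\e^{-1/2}$. Lemmas \ref{L:kernel} and \ref{L:side} give
\[
|\nabla_{t,x}u(1,r)|\lesssim X(3/2)r^{-3/2}+r\quad\text{for }r\le\e .
\]
So the $L^2$ norm of $\nabla_{t,x}u(1)$ on $\{r\le\e\}$ is $O(X(3/2)\e^{k-1}+\e^{k+3/2})$. On the other hand, by \eqref{Veps} and \eqref{en}, the same norm is $\gtrsim\e^{k-3/2}$.

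\underline{Step 2}. Let $T_j=2-1/(2j)$, $j\ge1$. The increasing sequence $X(T_j)$ is bounded, so there is a first $j$ such that $X(T_{j+1})\le2X(T_j)$. We set
\[
T=T_j,\qquad X=X(T_j),\qquad\delta=\frac{T_{j+1}-T_j}4=\frac1{8j(j+1)}.
\]
By Step 1 and the minimality of $j$,
\begin{equation}\label{Xlow}
X\gtrsim2^j\e^{-1/2}.
\end{equation}
Since $G$ is smooth and vanishes for $t\le1/2$, the supremum defining $X(T)$ is attained at two points $t_0<t_0+\la$ of $[1/2,T]$. This proves \eqref{max}.

\underline{Step 3}. Let $r=\min\{\la/64,\delta\}$. For $t\le T$ we have
\[
|\cP G(t,r)-G(t)|\le2Xr^{1/2}\le X\la^{1/2}/4.
\]
Hence, by Lemma \ref{L:side} and \eqref{rad},
\[
\frac A2\le\frac{|\cP G(t_0+\la,r)-\cP G(t_0,r)|}\la\le\sup_{t_0\le t\le T}|u(t,r)|+r^2\lesssim\e^{k-1}r^{-k}+1 .
\]
If $r=\delta$, the right hand side is $O(j^{2k})$, which contradicts \eqref{Xlow} for small $\e$. Thus $r=\la/64$ and, as $A\to+\infty$,
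\[
2^j\e^{-1/2}\la^{-1/2}\lesssim A\lesssim\e^{k-1}\la^{-k}.
\]
This gives $\la\lesssim\e$, $A\lesssim\la^{-k}$ and $j\lesssim|\log\la|$, and \eqref{sizes} follows.
\end{proof}

\subsection{High frequencies away from the axis}
We introduce the parameters
\begin{equation}\label{param}
\omega=\frac A\la,\qquad L=\la^{-\frac1{16(k+2)}},\qquad\rho=L\la .
\end{equation}
Note that $L^{k+2}\le A^{1/8}$. For $r\ge\rho/2$ the function $\sin u$ should be almost free of frequencies of order $\omega$. We now make this precise.

\begin{proposition}\label{P:tail}
For every $t\in[0,T+2\delta]$ there is a smooth radial function $\tilde u(t)$ such that
\[
\|u(t)-\tilde u(t)\|_{L^2}\lesssim\frac{L^{3/2}\rho^{k+1/2}}\omega,
\]
and $|\nabla^m\sin\tilde u|\lesssim(\omega/L)^m$ for $r\ge\rho/2$ and every $m\ge0$.
\end{proposition}
\begin{proof}
\underline{Step 1}. Let $M_0=\omega L^{-3/2}$, so that $\la M_0\ge\la^{-1/4}$. We claim that
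\begin{equation}\label{grad}
|\nabla u(t,r)|\lesssim M_0\quad\text{for }r\ge\rho/4,\ 0\le t\le T+2\delta.
\end{equation}
For $r\le\delta$, Lemmas \ref{L:kernel} and \ref{L:side} give $|\nabla u|\lesssim Xr^{-3/2}+1$, and $X\rho^{-3/2}=M_0$. For $r\ge\delta$, \eqref{rad} and \eqref{sizes} give $|\nabla u|\lesssim|\log\la|^{2k}$.

Let $S_M$ be the Fourier multiplier with symbol $\chi(|\xi|/M)$, and let $M_0\le M\le\omega$. Its kernel is a Schwartz function rescaled at length $1/M$. Since $M\rho\ge\la^{-1/4}$ and $\|\nabla u\|_{L^2}\lesssim1$, the values of $\nabla u$ on $\{r\le\rho/4\}$ contribute $O(\la^\infty)$ to the derivatives of $S_Mu$ on $\{r\ge\rho/2\}$. So \eqref{grad} gives $|\nabla^mS_Mu|\lesssim M^m$ on the latter set, for all $m\ge1$. By the chain rule,
\begin{equation}\label{sinS}
|\nabla^m\sin(S_Mu)|\lesssim M^m\quad\text{for }r\ge\rho/2,\ m\ge0.
\end{equation}

\underline{Step 2}. For $0\le j\le k+2$ we set
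\[
M_j=M_0L^{\frac j{2(k+2)}},\qquad N_j=\sup_{0\le t\le T+2\delta}\|(1-S_{M_j})u(t)\|_{L^2}.
\]
We split $\sin u=F_1+F_2$, where
\[
F_1=\big(1-\chi(2r/\rho)\big)\chi(r/4)\sin(S_{M_j}u).
\]
By \eqref{sinS}, $\|\nabla^mF_1\|_{L^2}\lesssim M_j^m$ for all $m$. As $M_j/M_{j+1}$ is a fixed positive power of $\la$, it follows that $\|(1-S_{M_{j+1}})F_1\|_{L^2}=O(\la^\infty)$.

Since $u=0$ for $r\ge4$, we have $|F_2|\le|u-S_{M_j}u|+\mathbf 1_{\{r\le\rho\}}$. Hence $\|F_2\|_{L^2}\lesssim N_j+\rho^{k+1/2}$. Finally, $\|(1-S_{M_{j+1}})v\|_{L^2}=O(\la^\infty)$ by \eqref{vj}, because $\e M_0\gtrsim\la^{-1/4}$.

The operator $(1-S_M)|\nabla|^{-1}\sin(t|\nabla|)$ has norm at most $1/M$ in $L^2$. Duhamel's formula therefore gives
\[
N_{j+1}\lesssim M_0^{-1}\big(N_j+\rho^{k+1/2}\big).
\]
Starting from $N_0\lesssim1$, and using $M_0^{-1}\le\rho$, we arrive at $N_{k+2}\lesssim M_0^{-1}\rho^{k+1/2}$. As $M_{k+2}=\omega/L$, the function $\tilde u=S_{\omega/L}u$ has the required properties.
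\end{proof}

\section{Existence of the blow-up solutions}\label{S5}

We first recall the form of the Green function. For $\psi\in C_c^\infty(0,2)$, let
\[
\Phi(t,x)=\frac1{4\pi}\Big(-\frac1{2\pi r}\partial_r\Big)^{k-1}\frac{\psi(t+r)}r .
\]
This is the advanced solution of $\Phi_{tt}-\Delta\Phi=\psi(t)\delta_0(x)$ in dimension $2k+1$. Expanding the derivatives,
\begin{equation}\label{Phi}
|S^{d-1}|\,r^{2k}\Phi=\sum_{l=0}^{k-1}a_l\,r^{k-l}\psi^{(k-1-l)}(t+r),\qquad a_0\neq0,
\end{equation}
where the $a_l$ depend only on $k$. Duhamel's formula at $x=0$, tested against $\psi$, reads
\begin{equation}\label{green}
\int_0^2\!\!\int_{\R^d}\Phi\sin u\,dx\,dt=\int_0^2v(t,0)\psi(t)\,dt-\int_0^2G'(t)\psi(t)\,dt .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
We keep the assumption and the notation of Section \ref{S4}, and we look for a contradiction in \eqref{green}.

\underline{Step 1}. We rescale at the scale given by Proposition \ref{P:scale}. Let
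\[
G_n(\tau)=\frac{G(t_0+\la\tau)-G(t_0)}{X\la^{1/2}}\quad\text{for }t_0+\la\tau\le T+4\delta,
\]
and let $G_n$ be constant for larger $\tau$. By \eqref{max}, $G_n\in\cG$, so that a subsequence converges in $\cG$. Replacing $u$ by $-u$ if necessary, we are in the setting of Section \ref{S3}. Let $y_n$, $\eta=\eta_n$ and $\phi=\phi_n$ be as defined there. We introduce the coordinates $(z,s)$ by
\[
t=t_0+\la(y_n-s+z),\qquad r=\la(s+z),
\]
so that $t+r=\bar t+2\la z$, where $\bar t=t_0+\la y_n$. We choose
\[
\psi(\bar t+2\la z)=e^{-iA\eta z}e^{-Az^2/2}\chi(2A^{1/4}z).
\]
By \eqref{sizes}, $\psi$ is supported in $(1/4,T+\delta)$. For every fixed $m$,
\begin{equation}\label{psi}
\psi^{(m)}(\bar t+2\la z)=\Big(\frac{-i\eta\omega}2\Big)^me^{-iA\eta z}\,b^{[m]}(\sqrt Az),
\end{equation}
where
\[
b^{[m]}(\z)=\Big(1+\frac{i}{\eta\sqrt A}\partial_\z\Big)^m\big[e^{-\z^2/2}\chi(2A^{-1/4}\z)\big]
\]
satisfies condition (b) of Section \ref{S3}.

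\underline{Step 2}. We estimate the right hand side of \eqref{green}. By \eqref{max} and \eqref{psi},
\[
\Big|\int G'\psi\Big|\le2X\int|t-\bar t|^{1/2}|\psi'(t)|\,dt\lesssim X\omega\,(\la A^{-1/2})^{3/2}=\la A^{5/4}.
\]
By \eqref{vj} and the Sobolev embedding, $|\partial_t^mv(t,0)|\lesssim\e^{-3/2-m}\lesssim\la^{-3/2-m}$. The function $\psi$ oscillates with frequency $\eta\omega/2$, and its envelope varies on the scale $\la A^{-1/2}$. Each integration by parts thus gains a factor $A^{-1/2}\le\la^{1/4}$, and $\int v(t,0)\psi\,dt=O(\la^\infty)$. Therefore
\begin{equation}\label{upper}
\Big|\iint\Phi\sin u\,dx\,dt\Big|\lesssim\la A^{5/4}.
\end{equation}

\underline{Step 3}. We write $\Phi=\Phi_1+\Phi_2$, with $\Phi_1=\chi(s/L)\Phi$, and we show that $\Phi_2$ is negligible. On its support $r\ge\rho/2\ge1/\omega$ and $t\le T+\delta$. By \eqref{Phi} and \eqref{psi},
\[
|\Phi_2|\lesssim\omega^{k-1}r^{-k}\langle\sqrt Az\rangle^{-2},\qquad\|\Phi_2(t)\|_{L^2}\lesssim\omega^{k-1}\la^{1/2}A^{-1/4}.
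\]
With $\tilde u$ as in Proposition \ref{P:tail}, we obtain
\begin{align*}
\Big|\iint\Phi_2(\sin u-\sin\tilde u)\,dx\,dt\Big|&\lesssim\omega^{k-2}\la^{1/2}A^{-1/4}L^{3/2}\rho^{k+1/2}\\
&=\la^3A^{k-2}\cdot A^{-1/4}L^{k+2}.
\end{align*}
In $\int\Phi_2\sin\tilde u\,dx$, for fixed $t$, we integrate by parts in $r$ against $e^{-iA\eta z}$, whose frequency is $\eta\omega/2$. A derivative of any other factor costs at most
\[
O\big(\omega/L+\sqrt A/\la+1/\rho\big)=O(\omega/L).
\]
So this integral is $O(\la^\infty)$. Since $L^{k+2}\le A^{1/8}$, we conclude that
\begin{equation}\label{far}
\iint\Phi_2\sin u\,dx\,dt=o(\la^3A^{k-2}).
\end{equation}

\underline{Step 4}. The support of $\Phi_1$ corresponds to a subset of the closure of $D_n$. There $t>0$, $r\le3\rho$ and $t+r\le T+\delta$. Hence Lemma \ref{L:side} gives
\[
u=A\phi(z,s)+E(z,s),\qquad|E|+|\nabla_{z,s}E|\lesssim\la^2L^2=o(L^{-k-1}).
\]
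Conditions (a) and (c) of Section \ref{S3} are thus satisfied. By \eqref{Phi} and \eqref{psi}, and since $dr\,dt=2\la^2dz\,ds$,
\[
\iint\Phi_1\sin u\,dx\,dt=2\la^3\sum_{l=0}^{k-1}a_l\Big(\frac{-iA\eta}2\Big)^{k-1-l}I^{[l]}.
\]
Here $I^{[l]}$ is the integral \eqref{I}, with $(s+z)^{k-l}$ in place of $(s+z)^k$ and with $b=b^{[k-1-l]}$. Taking absolute values, $|I^{[l]}|\lesssim L^{k+1}A^{-1/2}=o(1)$. So the terms with $l\ge1$ are $o(\la^3A^{k-2})$. Proposition \ref{P:osc} gives $|I^{[0]}|\gtrsim A^{-1}$. Recalling \eqref{far}, we find
\[
\Big|\iint\Phi\sin u\,dx\,dt\Big|\gtrsim\la^3A^{k-2}.
\]

Comparing with \eqref{upper}, we get $\la^2A^{k-13/4}\lesssim1$. But $\la^2\ge A^{-4}$ by \eqref{sizes}, so that $A^{k-29/4}\lesssim1$. This is impossible, because $A\to+\infty$ and $k\ge20$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $d_0=2k_0+1$. Theorem \ref{T2} provides data $(u_0,u_1)$ on $\R^{d_0}$ whose solution $u$ is unbounded as $t\to T_*\le2$. For $d>d_0$, write $x=(x',x'')\in\R^{d_0}\times\R^{d-d_0}$ and take the data $\chi(|x''|/3)(u_0,u_1)(x')$. By the finite speed of propagation, the corresponding solution coincides with $u(t,x')$ at $x''=0$, as long as it is smooth and $t<T_*$. Hence it blows up no later than $T_*$.
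\end{proof}

\begin{remark}
The size of $d_0$ is dictated by Proposition \ref{P:sphere} and by Step 4 of Proposition \ref{P:osc}, that is, by the need to exclude cancellations for every shape in $\cG$. The estimates of Sections \ref{S4} and \ref{S5} require no more than $k\ge20$.
\end{remark}

\end{document}
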